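\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{claim}[theorem]{Claim}

\DeclareMathOperator*{\Exp}{\mathbf{E}}
\DeclareMathOperator*{\Prob}{\mathbf{Pr}}
\DeclareMathOperator{\sens}{sens}
\newcommand{\zo}{\{0,1\}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Red}{\mathsf{Red}}
\newcommand{\wm}{w_{\max}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\sm}{\setminus}
\newcommand{\CETH}{\textsf{Crypto-ETH}}

\title{Almost Quadratic Lower Bounds for Pseudorandom\\ Generators from One-Way Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The best known constructions of a pseudorandom generator from an arbitrary one-way function on $n$ bits use a seed of length $\widetilde O(n^3)$ and make $\widetilde O(n^3)$ calls to the function. This overhead is the obstacle to basing the optimality of the efficient coding theorem of Lu, Oliveira, and Zimand \cite{LOZ22} on one-way functions. The best published general lower bound, due to Holenstein and Sinha \cite{HS12}, is $\Omega(n/\log n)$ calls, and it leaves open that a linear seed suffices.

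We prove that a polynomial overhead is necessary in both measures. The results hold for fully black-box constructions with arbitrary adaptivity, even for one bit of stretch.

\medskip\noindent\textbf{$\bullet$ Seed length.} The seed must have length at least $n^2/\log^6 n$.

\medskip\noindent\textbf{$\bullet$ Number of calls.} The generator must make at least $n^2/\log^8 n$ calls.

\medskip\noindent\textbf{$\bullet$ Stronger one-way functions.} If the security reduction may make $2^{O(\Delta)}$ queries, the bounds are $n^2/(\Delta\log^5 n)$ and $n^2/(\Delta^2\log^6 n)$. In particular, hardness $2^{n/\log^6 n}$ does not suffice for a linear seed.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Context and Background}

H{\aa}stad, Impagliazzo, Levin, and Luby \cite{HILL99} showed how to build a pseudorandom generator from any one-way function $f\colon\zo^n\to\zo^n$. The two standard measures of such a construction are its seed length $s$ and its number $q$ of calls to $f$. The seed length also governs security. A reduction to inverting $f$ cannot certify security beyond $2^{O(n)}$, so it can give security exponential in the seed length only if $s=O(n)$.

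This issue arises in time-bounded Kolmogorov complexity. Lu, Oliveira, and Zimand \cite{LOZ22} proved an efficient coding theorem for $\mathsf{rKt}$ that loses a constant factor. They showed that such a loss is unavoidable under \CETH, the hypothesis that some generator has security exponential in its seed length. They asked whether this hypothesis follows from exponentially hard one-way functions, noting that the known reductions are too lossy. We study the question behind theirs: how efficient can a construction of generators from one-way functions be?

\medskip\noindent\textbf{Upper bounds.} For regular functions, where all images have equally many preimages, $s=O(n\log n)$ and $q=O(n/\log n)$ suffice \cite{GKL93,HHR06}. For arbitrary functions, Haitner, Reingold, and Vadhan \cite{HRV13} obtained $s=\widetilde O(n^4)$ and $q=\widetilde O(n^3)$. Vadhan and Zheng \cite{VZ12} reduced the seed to $\widetilde O(n^3)$, and Mazor and Pass \cite{MP23} saved further logarithmic factors. All of these constructions are black-box.

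\medskip\noindent\textbf{Lower bounds.} Gennaro, Gertner, Katz, and Trevisan \cite{GGKT05} showed that stretching by $t$ bits takes $\Omega(t/\log n)$ calls. Viola \cite{Vio05} proved seed length bounds for certain parallel constructions. The work closest to ours is that of Holenstein and Sinha \cite{HS12}, who asked for the optimal $s$ and $q$ and proved $q=\Omega(n/\log n)$ for one bit of stretch. Their bound holds for regular functions, where it is tight, so any improvement has to exploit irregularity. Chen, G\"o\"os, Vadhan, and Zhang \cite{CGVZ18} proved that entropy flattening, the step that handles irregularity in known constructions, takes $\Omega(n^2)$ queries. That result does not bound the cost of generators, which need not use this step. We know of no published superlinear bound on $s$ or $q$ for general constructions.

\subsection{Results}

We consider fully black-box constructions \cite{RTV04}. As in the main theorem of \cite{HS12}, the construction uses $f$ at a single input length and the reduction receives no advice about the oracles. Both may be adaptive and computationally unbounded (see Definition~\ref{d:bb}).

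\subsubsection{Lower Bounds on the Seed Length and the Number of Calls}

\begin{theorem}\label{t:main}
Every fully black-box construction of a pseudorandom generator from a one-way function on $n$ bits satisfies, for all large $n$,
\[
s\ \ge\ \frac{n^2}{\log^6 n}\qquad\text{and}\qquad q\ \ge\ \frac{n^2}{\log^8 n}.
\]
\end{theorem}

Each bound holds regardless of the polynomial that bounds the other parameter. Thus arbitrary one-way functions are polynomially more expensive to use than regular ones, in both measures. Up to logarithmic factors, the quadratic bound known for flattening holds for the generator itself.

\subsubsection{A Trade-off for Stronger One-Way Functions}

If $f$ is assumed to be harder, the reduction can afford more. We say that it has \emph{loss} $\Delta$ if it makes $2^{O(\Delta)}$ queries and inverts with probability $2^{-O(\Delta)}$. Theorem~\ref{t:main} is the case $\Delta=\log n$ of the next result.

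\begin{theorem}\label{t:general}
Let $\log n\le\Delta(n)\le n/\log^5 n$. Every fully black-box construction with loss $\Delta$ satisfies, for all large $n$,
\[
s\ \ge\ \frac{n^2}{\Delta\log^5 n}\qquad\text{and}\qquad q\ \ge\ \frac{n^2}{\Delta^2\log^6 n}.
\]
\end{theorem}

For instance, hardness $2^{n^\alpha}$ with $0<\alpha<1$ requires a seed of length $n^{2-\alpha-o(1)}$. So the question from \cite{LOZ22} cannot be settled by a better general-purpose black-box construction. The theorem does not exclude constructions designed only for hardness $2^{\Omega(n)}$.

\subsection{Techniques}

We must exhibit a function $f$ and a distinguisher for $G^f$ that does not help to invert $f$. Our distinguisher compares a \emph{score} $\Phi(z,f)$, a weighted count of the computations that output $z$, with a random threshold. It is useless for inversion if the score is \emph{stable}, meaning that it barely changes when all preimages of one value $y$ are erased. Tracking the effect of a local change of $f$ goes back to \cite{Sim98,HH09}. Random thresholds are also used in \cite{ADV26}.

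As in \cite{HS12}, the danger is that fixing some of the answers, while leaving their preimages free, may already make $z$ likely. The oracle of \cite{HS12} refuses to answer in this situation, and is analysed by a concentration bound in the style of Kim and Vu \cite{KV00} for polynomials of degree $q$. This loses a factor of $n^{O(q)}$, while only $2^{O(n)}$ is affordable, so the method stops at $q\approx n/\log n$. We go further in two steps.

\medskip\noindent\textbf{Few calls are critical (Section~\ref{s:run}).} We choose $f$ so that a random input has about $2^{kH}$ siblings, where $H=\Theta(n/\log n)$ and the \emph{level} $k$ is geometrically distributed. Informally, a call is critical if freeing its preimage costs a factor of less than $2^{H/2}$ in the probability of the output. Raising the level of a critical call by one turns this cost into a gain, and makes the run only twice less likely. Only about $\min(s,q)/n$ calls can yield a gain together, up to logarithmic factors, so few calls are critical. The argument is reminiscent of the isolation lemma \cite{MVV87}. An encoding argument shows that the conclusion persists when an adversary frees non-critical calls one after another.

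\medskip\noindent\textbf{Recursive normalization (Section~\ref{s:score}).} The reduction may query highly atypical strings $z$, so stability is needed for all $z$. We enforce it by scaling down every family of computations through $y$ whose total weight is too large, in the spirit of sensitivity tests in differential privacy \cite{DL09}. The scaling factors depend on $f$ and must be stable too, which leads to a recursion. Two devices make it work. First, we average over random erasures of $f$, so that restoring the preimages of one value can decrease a weight by at most a polynomial factor. Second, we apply concentration only to the critical calls, so the degree grows by far less than $n$ per level. Each level of the recursion multiplies the error by a polynomial, which we can afford because the initial error is $2^{-\Omega(H)}$.

\section{Preliminaries}\label{s:prelim}

Logarithms are in base $2$. We write $[E]$ for the indicator of a statement $E$, and $a^+=\max(a,0)$. We often use that $\sum_{\Lambda\subseteq[q]}q^{-|\Lambda|}<3$.

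\begin{definition}[Fully black-box construction]\label{d:bb}
A \emph{fully black-box construction with loss $\Delta$} is a pair of oracle algorithms $(G,\Red)$. For each $f\colon\zo^n\to\zo^n$, the deterministic algorithm $G^f$ maps $s$ bits to $s+1$ bits with at most $q$ calls, where $s,q\le\mathrm{poly}(n)$. For every constant $c$ there is $T=2^{O(\Delta)}$ such that the following holds for all large $n$, all $f$, and all $B\colon\zo^{s+1}\to\zo$. If
\[
\Prob_u[B(G^f(u))=1]-\Prob_z[B(z)=1]\ \ge\ n^{-c},
\]
then for uniform $x$ the randomized algorithm $\Red^{f,B}(c,f(x))$ makes at most $T$ queries and outputs a preimage of $f(x)$ with probability at least $1/T$. If no loss is specified, $\Delta=\log n$.
\end{definition}

Longer outputs can be truncated to $s+1$ bits. We may assume that $G$ makes exactly $q\ge1$ calls, at distinct points.

\medskip\noindent\textbf{Parameters.} Suppose that Theorem~\ref{t:general} fails for $(G,\Red)$. Then one of the following holds for infinitely many $n$:
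\[
\text{(S)}\quad s\le \frac{n^2}{\Delta\log^5n},\qquad\qquad \text{(Q)}\quad q\le\frac{n^2}{\Delta^2\log^6 n}.
\]
Fix one such case and a large such $n$ for the rest of the paper. Let $p$ be a fixed power of $n$ with $p\ge n,s,q$. Let $\eps=p^{-10}$, and let $T\ge p$ be the bound of Definition~\ref{d:bb} for advantage $\eps$. Set
\begin{gather*}
\lambda=T^{14},\qquad \kappa=\lceil10\log p\rceil,\qquad H=\Big\lfloor \frac n{4\kappa+8}\Big\rfloor,\qquad \wm=2^{-3n/4},\\
D=\Big\lfloor\frac n{\Delta\log^4n}\Big\rfloor,\qquad m=\Big\lceil\frac{2nD}H\Big\rceil,\qquad R=\Big\lfloor\frac n{\Delta\log^{3/2}n}\Big\rfloor .
\end{gather*}
Then $\log\lambda=O(\Delta)$, $H=\Theta(n/\log n)$, $D\ge2$, and
\begin{equation}\label{e:par}
(D+m+R)\,\Delta=o(H),\qquad R/m=\Omega(\log^{3/2}n).
\end{equation}
In case (S) we have $s=o(nD)$. In case (Q) we have $q\le RD$ and $q\Delta=o(nD)$.

\medskip\noindent\textbf{The random function.} Write $\bot$ for $0^n$, and call the other $n$-bit strings \emph{labels}. Let $\pi(i)=2^{-i}$ for $1\le i<\kappa$ and $\pi(\kappa)=2^{1-\kappa}$. Note that $\pi(i)\le2\pi(i+1)$ for $i<\kappa$. For $t\in\{0,2\}$, the experiment $\cE_t$ is as follows.
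\begin{enumerate}
\item Independently for each label $y$, and for $1\le i\le\kappa$, give $y$ \emph{level} $i$ and \emph{weight} $w_y=2^{(i+t)H-n}$ with probability $(1-2/\lambda)\,\pi(i)\,2^{-(i+t)H}$. With the remaining probability set $w_y=0$. Let $w_\bot=1-\sum_yw_y$, and abort if $w_\bot<0$.
\item Draw the values $f(x)$ independently from the distribution $w$.
\item Run $G^f$ on a uniform seed.
\end{enumerate}
We work in $\cE_0$ unless stated otherwise. Every label has weight at most $\wm$, so a sum of label weights has variance at most $\wm$. By Chebyshev's inequality, for every fixed set $Y$ of at most $q$ labels,
\begin{equation}\label{e:typ}
\Big|\sum_{y\notin Y}w_y-(1-2/\lambda)\Big|\le\frac1{2\lambda}
\end{equation}
except with probability $2^{-n/2}$. Here and below, $y$ ranges over labels. Inequality \eqref{e:typ} implies that $w$ is \emph{balanced}, meaning that $1/\lambda\le w_\bot\le3/\lambda$.

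For a set $Z$ of labels, $f\sm Z$ is obtained from $f$ by replacing all values in $Z$ with $\bot$. We write $f\sm y$ for $f\sm\{y\}$, and $\Exp_y$ for the expectation over $f$ given $f\sm y$.

\begin{fact}\label{f:erase}
Fix a balanced $w$. Given $f\sm Z$, the values of $f$ are independent, and $f(x)=y$ has probability at most $w_y/w_\bot\le\lambda w_y$ for each $x$ and each $y\in Z$.
\end{fact}

\noindent\textbf{Transcripts.} A \emph{transcript} $\tau=(u,y_1,\dots,y_q)$ consists of a seed and $q$ \emph{distinct} labels. Running $G$ on $u$ with these answers determines the queries $x_1,\dots,x_q$ and an output $z$. We write $\tau\to z$, and call $(x_i,y_i)$ the \emph{edge} at position $i$. For $\Lambda\subseteq[q]$ and a function $g$, put
\[
\mu^g_\Lambda(\tau)=2^{-s}\prod_{i\in\Lambda}w_{y_i}\prod_{i\notin\Lambda}[g(x_i)=y_i].
\]
This is the probability of $\tau$ when the calls in $\Lambda$ are answered by fresh samples from $w$ and the others by $g$. Hence $\sum_\tau\mu_\Lambda^g(\tau)\le1$. We call the positions in $\Lambda$ \emph{lazy}.

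\medskip\noindent\textbf{Stable scores.} Fix a balanced $w$ and $\theta>0$. A function $\Phi(z,f)\ge0$ is a \emph{$\theta$-stable score} if for every label $y$, with probability at least $1-1/\lambda$ over $f\sm y$,
\begin{equation}\label{e:stable}
\Exp\nolimits_y\big|\Phi(z,f)-\Phi(z,f\sm y)\big|\ \le\ \frac3\lambda\big(\theta+\Phi(z,f\sm y)\big)\qquad\text{for all }z.
\end{equation}

\begin{lemma}\label{l:crit}
Let $w$ be balanced, let $\Phi$ be $\theta$-stable, and let $\varphi=\min(1,\Phi/\theta)$. Then
\[
\Exp_{f,u}\varphi(G^f(u),f)-\Exp_{f,z}\varphi(z,f)<2\eps .
\]
\end{lemma}

\begin{proof}
Choose independent uniform $t_z\in(0,1]$, and let $B_f(z)=[\varphi(z,f)\ge t_z]$. If the lemma fails, then $B_f$ has advantage at least $\eps$ with probability at least $\eps$. So $\Red^{f,B_f}$ inverts with overall probability at least $\eps/T\ge T^{-11}$.

We bound this probability from above. We have
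\[
\sum_y\Exp\big|2^{-n}|f^{-1}(y)|-w_y\big|\le\sum_y\sqrt{2^{-n}w_y}\le2^{-H/2}.
\]
Hence, at an additive cost of $2^{-H/2}+3/\lambda$, we may assume that the challenge is a label $y$ chosen independently of $f$. At a further cost of $1/\lambda$, fix $f\sm y$ satisfying \eqref{e:stable}.

Run $\Red$ on $y$ with the oracles $f\sm y$ and $B_{f\sm y}$. This run is independent of the remaining randomness in $f$. By Fact~\ref{f:erase}, it queries or outputs a point of $f^{-1}(y)$ with probability at most $(T+1)\lambda\wm$. When it first queries a string $z$, the threshold $t_z$ is fresh. So $B_f(z)\ne B_{f\sm y}(z)$ with probability
\[
\Exp\nolimits_y|\varphi(z,f)-\varphi(z,f\sm y)|\le\frac{\Exp_y|\Phi(z,f)-\Phi(z,f\sm y)|}{\max(\theta,\Phi(z,f\sm y))}\le\frac6\lambda .
\]
If none of these events occurs, the real run is the same and fails. The total is at most $12T/\lambda<T^{-11}$, a contradiction.
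\end{proof}

\section{The Structure of a Typical Run}\label{s:run}

In this section, $\tau=(u,y_1,\dots,y_q)$ is the run in the experiment and $z$ is its output. Let
\[
N=\Prob_{u'}[G^f(u')=z]\ \ge 2^{-s}.
\]
For $J\subseteq\Lambda\subseteq[q]$, let $A(\Lambda,J)$ be the sum of $\mu^f_\Lambda(\tau')$ over all transcripts $\tau'\to z$ with $y'_j=y_j$ for $j\in J$. When a sequence of positions is used as a set, we mean its set of entries.

\begin{definition}[Good run]\label{d:good}
A run is \emph{good} if $w$ is balanced, $\tau$ is a transcript, and there are sets $U(J)\subseteq[q]$, for all sequences $J\in[q]^d$ with $0\le d\le D$, with the following properties.
\begin{itemize}
\item[(i)] $|U(J)|\le R(d+1)$, and $U(J)$ contains $J$ as well as $U(J')$ for every prefix $J'$ of $J$.
\item[(ii)] Call $J=(j_1,\dots,j_d)$ \emph{legal} if $j_i\notin U(j_1,\dots,j_{i-1})$ for all $i$. If $J$ is legal, $d\ge1$, $\Lambda\supseteq J$, and $|\Lambda|\le R(d+1)$, then $A(\Lambda,J)\le2^{-dH/3}N$.
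\end{itemize}
\end{definition}

One should think of $U(J)$ as the calls that are critical at some point while the calls in $J$ are being freed.

\begin{lemma}\label{l:good}
The run is good with probability $1-O(p^{-9})$. Moreover, the sets can be chosen so that
\[
\Prob[\text{the run is good and }U(\emptyset)\neq\emptyset]\ \le\ 2q\cdot\Prob[N\ge2^{H/10-s}]+o(1).
\]
\end{lemma}

\subsection{Useful Lemmas}

Suppose that $\tau$ is a transcript. Let $Y=\{y_1,\dots,y_q\}$, and let $k=(k_1,\dots,k_q)$ be the levels of these labels. Let $f^\circ$ be $f\sm Y$ with the $q$ edges of $\tau$ restored. Put $\cG=(\tau,f^\circ,(w_y)_{y\notin Y})$, and call $\cG$ \emph{typical} if \eqref{e:typ} holds.

\begin{lemma}\label{l:levels}
With probability at least $1-p^{-12}$, the run is a transcript and $\cG$ is typical. Given a typical $\cG$, the levels $k_j$ are independent with law $\pi$. Given also $k$, the values of $f$ outside $\{x_1,\dots,x_q\}$ are independent, and each equals a given $y\in Y$ with probability at most $\lambda w_y$. Finally, the probabilities of any pair $(\tau,k)$ in $\cE_0$ and in $\cE_2$ are within a factor of $2$.
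\end{lemma}

\begin{proof}
For balanced $w$, the run fails to be a transcript with probability at most $3q/\lambda+q^2\wm$. The probability of an outcome $(w,\tau,f^\circ)$ is
\[
\prod_y\Prob[w_y]\cdot2^{-s}\prod_jw_{y_j},
\]
times the probability of the values of $f^\circ$ outside $\{x_1,\dots,x_q\}$. The last factor depends only on $\cG$. In both experiments, $\Prob[w_{y_j}]\,w_{y_j}=(1-2/\lambda)2^{-n}\pi(k_j)$. If $\cG$ is typical, every choice of $k$ gives a balanced $w$. This proves the second statement, and the third follows as in Fact~\ref{f:erase}. Summing over $f^\circ$ shows that, given $(\tau,k)$, the weights outside $Y$ have their original law conditioned on not aborting. The first and last statements now follow from \eqref{e:typ}.
\end{proof}

For $S\subseteq[q]$, define
\[
V_S=\lambda^{2|S|}\sum_{(\tau',\Lambda)}q^{-|\Lambda|}\mu^{f^\circ}_\Lambda(\tau').
\]
The sum is over $\tau'\to z$ and $\Lambda\subseteq[q]$ such that $\{y'_i:i\in\Lambda\}\cap Y=\{y_j:j\in S\}$. The labels of a transcript are distinct, so
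\[
V_S=V_S(k)=c_S\cdot2^{H\sum_{j\in S}k_j},
\]
where $c_S$ depends only on $\cG$. This defines $V_S(k)$ for every integer vector $k$. We write $k+t$ for the result of adding $t$ to all coordinates. The term with $\tau'=\tau$ and $\Lambda=S$ gives
\begin{equation}\label{e:floor}
V_S(k)\ge2^{-s-n|S|}.
\end{equation}

\begin{lemma}\label{l:ceiling}
With probability $1-O(p^{-10})$,
\begin{equation}\label{e:ceil}
V_S(k+2)\le2^{nD-s}\qquad\text{for all }S\subseteq[q].
\end{equation}
\end{lemma}

\begin{proof}
Assume (S), and let $\cG$ be typical. After the levels in $Y$ are raised by $2$, the label weights are still at most $\wm$ and sum to at most $1$. For each $\Lambda$, the lazy answers include $|S|$ prescribed labels with probability at most $(q\wm)^{|S|}$. Hence $V_S(k+2)\le3(\lambda^2q\wm)^{|S|}\le3\le2^{nD-s}$.

Assume (Q). Let $\bar w_{y_j}=2^{(k_j+2)H-n}$, and let $\bar w_y=2^{-n}$ for $y\notin Y$. Define
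\[
\Gamma(\tau,k)=\sum_{\tau'\to z}2^{-s}\prod_{i=1}^q\Big([(x'_i,y'_i)\text{ is an edge of }\tau]+\bar w_{y'_i}\Big).
\]
The weights outside $Y$ are independent with mean at most $2^{-n}$, up to conditioning on an event of probability at least $1/2$. An edge of $f^\circ$ with label in $Y$ is an edge of $\tau$. Therefore
\begin{equation}\label{e:gamma}
\Exp\Big[\sum_SV_S(k+2)\ \Big|\ \tau,k\Big]\le2(2\lambda^2)^q\,\Gamma(\tau,k)=2^{o(nD)}\,\Gamma(\tau,k).
\end{equation}

We bound $\Gamma$ using the security of $G$. Fix a balanced $w$ from $\cE_2$, let $\theta=2^{nD/2-s}$, and let
\[
\Phi(z',f)=\sum_{\tau'\to z'}2^{-s}\prod_{i=1}^q\Big([f(x'_i)=y'_i]+\lambda^2w_{y'_i}+2^{-n}\Big).
\]
Restoring a label $y$ affects at most one factor of each term. That factor is at least $\lambda^2w_y$, and its expected increase is at most $\lambda w_y$. So $\Phi$ is $\theta$-stable. Also, $\sum_{z'}\Phi(z',f)\le(\lambda^2+2)^q=2^{o(nD)}$, so $\Phi/\theta$ has mean at most $\eps$ on a uniform string. By Lemma~\ref{l:crit}, $\Prob[\Phi(G^f(u),f)\ge\theta]\le3\eps$.

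In $\cE_2$ we have $\Gamma(\tau,k)\le\Phi(z,f)$. Hence $\Prob[\Gamma\ge\theta]=O(\eps)$ in $\cE_2$, and also in $\cE_0$ by Lemma~\ref{l:levels}. If $\Gamma<\theta$, then \eqref{e:gamma} and Markov's inequality show that \eqref{e:ceil} fails with probability at most $2^{-nD/3}$.
\end{proof}

Since $V_S(k+2)=2^{H|S|}V_S(k+1)$, inequality \eqref{e:ceil} gives
\begin{equation}\label{e:small}
V_S(k+1)\ge2^{-s-nD}\quad\Longrightarrow\quad|S|\le m .
\end{equation}

\subsection{Few Calls Are Critical}

\begin{proof}[Proof of Lemma~\ref{l:good}]
Let $M(J)=\max_{S\supseteq J}V_S(k)$. By \eqref{e:floor}, $M(J)\ge2^{-s-nD}$ if $|J|\le D$. For a sequence $J$ of length $d\le D$, with prefixes $J_0,\dots,J_d$, define
\[
U(J)=\big\{j:\ M(J_i\cup\{j\})>2^{-H/2}M(J_i)\text{ for some }0\le i\le d\big\}.
\]
The inclusions in Item (i) are immediate. We next bound the size.

\begin{claim}\label{c:encode}
Fix a typical $\cG$ and a sequence $J$ of length $d\le D$. Let $\mathcal B$ be the set of $k\in[\kappa-1]^q$ that satisfy \eqref{e:ceil} and $|U(J)|>R(d+1)$. Then $\Prob[k\in\mathcal B]\le n^{2(d+1)}2^{-t}$, where $t=\lfloor R(d+1)/(4m)\rfloor$.
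\end{claim}

\begin{proof}[Proof of Claim~\ref{c:encode}]
Consider pairs $(k,X)$ with $k\in\mathcal B$, $X\subseteq U(J)$, and $|X|=t$. Each $k$ is in at least $(4m)^t$ pairs. We encode a pair by the vector $k'=k+\mathbf 1_X$, the integers $v_i=\lfloor\log M(J_i)\rfloor$ computed at $k$, and $t$ numbers in $[m]$. Each $v_i$ has at most $2nD+1\le n^2$ possible values.

The decoder maintains a set $X'\subseteq X$, initially empty, and knows $k''=k'-\mathbf 1_{X'}$. While $|X'|<t$, it finds the first pair $(i,S)$ with $S\supseteq J_i$ and $V_S(k'')\ge2^{v_i+1}$.

Such a pair exists. Indeed, take $j\in X\sm X'$. As $j\in U(J)$, there are $i$ and $S\supseteq J_i\cup\{j\}$ with $V_S(k)>2^{-H/2}M(J_i)$, and $V_S(k'')\ge2^HV_S(k)$. Conversely, the set $S$ found by the decoder meets $X\sm X'$, since otherwise $V_S(k'')=V_S(k)\le M(J_i)<2^{v_i+1}$. By \eqref{e:small}, $|S|\le m$. So the next number in $[m]$ can name an element of $S\cap(X\sm X')$, which is added to $X'$.

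The encoding is therefore injective. Since $k$ is at most $2^t$ times as likely as $k'$, summing over all pairs gives $\Prob[k\in\mathcal B]\cdot(4m)^t\le2^tn^{2(d+1)}m^t$.
\end{proof}

By \eqref{e:par}, $t=\Omega((d+1)\log^{3/2}n)$. A union bound over $d$ and over the $q^d$ sequences thus costs $n^{-\omega(1)}$. Some level equals $\kappa$ with probability at most $2p^{-9}$. With Lemmas~\ref{l:levels} and~\ref{l:ceiling}, Item (i) holds with probability $1-O(p^{-9})$.

For Item (ii), we first compare $A$ with $M$. Condition on $k$ and a typical $\cG$. Consider a term $\tau'$ of $A(\Lambda,J)$, and let $I$ be the set of positions outside $\Lambda$ whose edges are not in $f^\circ$. The term vanishes unless all labels at $I$ lie in $Y$. In that case its expectation is at most $\lambda^{|I|}\mu^{f^\circ}_{\Lambda\cup I}(\tau')$, by Lemma~\ref{l:levels}. The pair $(\tau',\Lambda\cup I)$ occurs in some $V_S$ with $S\supseteq J$ and $|S|\ge|I|$. As $\lambda\ge q$, we get
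\[
\Exp[A(\Lambda,J)]\le q^{|\Lambda|}\sum_{S\supseteq J}V_S .
\]
Apply Markov's inequality with factor $\lambda(2q)^{|\Lambda|}$ to every pair $J\subseteq\Lambda$. The total failure probability is at most $3/\lambda$. Under \eqref{e:ceil}, the sets with $|S|>m$ contribute at most $2^{nD-s}\sum_{i>m}(q2^{-2H})^i\le2^{-s-nD}$ to the sum. So for all $J\subseteq\Lambda$ with $|J|\le D$,
\begin{equation}\label{e:AM}
A(\Lambda,J)\le2\lambda(2q^2)^{|\Lambda|}(q+1)^m\,M(J).
\end{equation}

Next we compare $M(\emptyset)$ with $N$. Let $\Psi(z')=\sum_{\tau'\to z'}\sum_\Lambda q^{-|\Lambda|}\mu_\Lambda^f(\tau')$, so that $\sum_{z'}\Psi(z')\le3$. Given $w$ and $f$, the output $z$ has probability $N$. Hence $\Prob[\Psi(z)>\lambda N]\le3/\lambda$. By \eqref{e:small}, $M(\emptyset)\le\lambda^{2m}\Psi(z)$. Thus, with probability $1-O(p^{-10})$,
\begin{equation}\label{e:MN}
M(\emptyset)\le\lambda^{2m+1}N=2^{o(H)}N .
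\end{equation}
A legal $J$ has $M(J)\le2^{-dH/2}M(\emptyset)$ by the definition of $U$. Now \eqref{e:par}, \eqref{e:AM}, and \eqref{e:MN} give Item (ii).

Finally, suppose that $j\in U(\emptyset)$ and $k_j<\kappa$. Since $M(\emptyset)\ge2^{-s}$, raising $k_j$ by one yields $M(\emptyset)\ge2^{H/2-s}$. For fixed $j$ this map is injective, and it loses at most a factor of $2$ in probability. Therefore
\[
\Prob[U(\emptyset)\ne\emptyset]\le2q\cdot\Prob[M(\emptyset)\ge2^{H/2-s}]+O(p^{-9}),
\]
and \eqref{e:MN} completes the proof.
\end{proof}

\section{A Stable Score}\label{s:score}

Throughout this section, fix a balanced $w$, a threshold $\theta\in[2^{-s}/\lambda,\,1]$, and $R_0\in\{0,R\}$. Put
\[
\rho=\frac1{2q},\qquad \ell=p^6,\qquad C=2(\ell q+2\lambda^2),\qquad K=\frac{qC}\rho=2^{O(\Delta)}.
\]
The letter $Z$ denotes a random set that contains each label independently with probability $\rho$.

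\subsection{The Construction}

\noindent\textbf{States.} A \emph{state} $\sigma$ of depth $d\in\{0,\dots,D\}$ consists of:
\begin{itemize}
\item an output $z$;
\item disjoint sets $\Lambda$ and $\Pi$ of \emph{lazy} and \emph{pinned} positions, with $|\Lambda\cup\Pi|\le R(d+1)$;
\item a set $J\subseteq\Lambda$ of $d$ \emph{marked} positions;
\item a label for each marked position, and an edge for each pinned position.
\end{itemize}
Positions outside $\Lambda\cup\Pi$ are \emph{open}. At depth $0$ we require all positions to be open, so there is one such state $\sigma_z$ for each $z$. In case (Q), we require that states of depth $D$ have no open position.

We write $\tau\in\sigma$ if the transcript $\tau$ has the prescribed output, labels, and edges. Define
\[
\mu_\sigma^g(\tau)=2^{-s}\prod_{i\in\Lambda}w_{y_i}\prod_{i\text{ open}}[g(x_i)=y_i],\qquad\quad
\theta_\sigma=\theta\cdot2^{-dH/10}K^{-|\Lambda\cup\Pi|}.
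\]
The $d$ marked labels are prescribed, which gives the first bound below. The second follows from \eqref{e:par}.
\begin{equation}\label{e:state}
\sum_{\tau\in\sigma}\mu^g_\sigma(\tau)\le\wm^d,\qquad\quad \theta_\sigma\ge\theta\,2^{-dH/9}\ge2^{-s-DH}.
\end{equation}

Let $d<D$ and $\tau\in\sigma$. Let $j$ be open, let $P$ be a set of other open positions, and let $\Pi'\subseteq P$. The corresponding \emph{child} of $\sigma$ has depth $d+1$. It makes $j$ lazy and marked, pins $\Pi'$, and makes $P\sm\Pi'$ lazy, taking the new label and edges from $\tau$. We call $P$ \emph{admissible} for $(\sigma,j)$ if these $2^{|P|}$ children are states. Some $P$ is always admissible, using $q\le RD$ in case (Q). Sums over $P$ range over admissible sets.

We say that $Z$ \emph{fits} $(\sigma,\tau,P)$ if it contains the labels of $\tau$ at $P$ and none of its labels at the other open positions of $\sigma$. This has probability at least $\rho^{|P|}/2$.

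\medskip\noindent\textbf{Weights.} We define $a_\sigma(\tau,g)\in(0,1]$, for $\tau\in\sigma$ and all functions $g$, by downward induction on the depth. At depth $D$, let $a_\sigma=1$. Whenever $a_\sigma$ has been defined, let
\[
F_\sigma(g)=\sum_{\tau\in\sigma}\mu^g_\sigma(\tau)\,a_\sigma(\tau,g),\qquad\quad
\hat a_\sigma(\tau,g)=a_\sigma(\tau,g)\cdot\frac{\theta_\sigma}{\theta_\sigma+F_\sigma(g)}.
\]
This normalization guarantees that for every $g$,
\begin{equation}\label{e:cap}
\sum_{\tau\in\sigma}\mu^g_\sigma(\tau)\,\hat a_\sigma(\tau,g)\le\theta_\sigma .
\end{equation}
At depth $d<D$, let $h_{\sigma,j,P}(\tau,g)$ be the harmonic mean of $\hat a_{\sigma'}(\tau,g)$ over the $2^{|P|}$ children $\sigma'$, and let
\begin{align*}
b_{\sigma,j,P}(\tau,g)&=\Exp_Z\big[\,h_{\sigma,j,P}(\tau,g\sm Z)\ \big|\ Z\text{ fits }(\sigma,\tau,P)\big],\\
a_\sigma(\tau,g)&=\min\Big\{1,\ \min_{j\text{ open}}\ \sum_Pb_{\sigma,j,P}(\tau,g)\Big\}.
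\end{align*}
An empty minimum is $+\infty$.

\begin{fact}\label{f:indep}
If $y$ is the label of $\tau$ at a position in $P\cup\{j\}$, then $b_{\sigma,j,P}(\tau,g)=b_{\sigma,j,P}(\tau,g\sm y)$.
\end{fact}

\begin{proof}
If the position is in $P$, every fitting $Z$ contains $y$. If it is $j$, then $y$ is a marked label in all the children and their descendants. No transcript in these states has $y$ at an open position, and the definitions consult $g$ only through open positions.
\end{proof}

\noindent\textbf{The score.} For $\tau\to z$ and $P_0\subseteq[q]$ with $|P_0|\le R_0$, let
\[
c_{P_0}(\tau,g)=\min\Big\{1,\ \min_{j\notin P_0}\ \sum_{P\supseteq P_0}b_{\sigma_z,j,P}(\tau,g)\Big\},
\]
and define
\begin{equation}\label{e:score}
\Phi(z,g)=\sum_{\tau\to z}\ \sum_{|P_0|\le R_0}2^{-s}c_{P_0}(\tau,g)\prod_{i\in P_0}\big([g(x_i)=y_i]+\lambda^2w_{y_i}\big)\prod_{i\notin P_0}[g(x_i)=y_i].
\end{equation}

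\subsection{Good Runs Keep Their Weight}

\begin{lemma}\label{l:honest}
If a run $\tau$ of $G^f$ is good, $|U(\emptyset)|\le R_0$, and $N\le2^{H/9}\theta$, then $c_{U(\emptyset)}(\tau,f)\ge1/2$.
\end{lemma}

\begin{proof}
Call a state $\sigma\ni\tau$ of depth $d\ge1$ \emph{safe} if its marked positions can be ordered as a legal sequence $J$ with $\Lambda\cup\Pi=U(J)$. At depth $D$ in case (Q), we only require that they can be ordered as a legal sequence.

Let $\sigma$ be safe, and let $g=f\sm Z_0$ for any set $Z_0$. The pinned edges of $\sigma$ come from $\tau$, so they are edges of $f$. By Definition~\ref{d:good} and \eqref{e:state},
\[
F_\sigma(g)\le A(\Lambda,J)\le2^{-dH/3+H/9}\,\theta\le2^{-H/9}\theta_\sigma .
\]
If $d<D$ and $j$ is open, then $(J,j)$ is legal. Take $P=U(J,j)\sm(U(J)\cup\{j\})$, or all remaining open positions if $d=D-1$ in case (Q). This $P$ is admissible and all its children are safe. By downward induction,
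\[
\hat a_\sigma(\tau,f\sm Z_0)\ge(1+2^{-H/9})^{-(D-d+1)}\ge1/2
\]
for all safe $\sigma$ and all $Z_0$. At the root, given $j\notin U(\emptyset)$, take $P=U(j)\sm\{j\}$. It contains $U(\emptyset)$ and its children are safe, so $b_{\sigma_z,j,P}(\tau,f)\ge1/2$.
\end{proof}

\subsection{Bounding the Contribution of a Label}

The next lemma bounds the weight of the transcripts that can appear when a label $y$ is restored. We use the moment method for upper tails of polynomials (compare \cite{KV00,JOR04,HS12}).

\begin{lemma}\label{l:conc}
Fix a state $\sigma$ of depth less than $D$, an open position $j$, an admissible $P$, a label $y$, and a set of labels $Z_0$. Let $O$ be the set of open positions outside $P\cup\{j\}$. Let $g=f\sm Z_0$, and define
\[
X_{\sigma,j,P}=\sum_{\substack{\tau\in\sigma\\y_j=y}}2^{-s}\,b_{\sigma,j,P}(\tau,g)\prod_{i\in\Lambda\cup\{j\}}w_{y_i}\prod_{i\in O}[g(x_i)=y_i]\prod_{i\in P}\big([g(x_i)=y_i]+\lambda^2w_{y_i}\big).
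\]
Then $\Exp_f\big(X_{\sigma,j,P}-4q^{-|P|}2^{-H/10}\theta_\sigma\big)^+\le2^{p^2-\ell}$.
\end{lemma}

\begin{proof}
Let $X_Z$ be the same sum with $b_{\sigma,j,P}(\tau,g)$ replaced by $[Z\text{ fits}]\cdot h_{\sigma,j,P}(\tau,g\sm Z)$. Then $X_{\sigma,j,P}\le2\rho^{-|P|}\Exp_ZX_Z$.

Fix $Z$ and condition on $g\sm Z$. If $Z$ fits, the factors at positions in $O$ are the same for $g$ and $g\sm Z$. So $X_Z$ is now a polynomial with fixed nonnegative coefficients in the indicators $[g(x)=y']$ with $y'\in Z$. By Fact~\ref{f:erase}, indicators at different points are independent, and they have means at most $\lambda w_{y'}$.

Let $E$ be a set of at most $\ell q$ edges, and condition further on their presence in $g$. The product over $P$ in the term of $\tau$ then has expectation at most
\[
\prod_{i\in P}\big([(x_i,y_i)\in E]+2\lambda^2w_{y_i}\big).
\]
Expand this product. Group the terms by the set $\Pi'\subseteq P$ where the first summand is chosen, and by the edges at $\Pi'$. Each group lies in a single child $\sigma'$, and each $\Pi'$ has at most $(\ell q)^{|\Pi'|}$ groups. All the children have the same threshold $\theta'\le2^{-H/10}K^{-|P|}\theta_\sigma$. The harmonic mean satisfies $h_{\sigma,j,P}\le2^{|P|}\hat a_{\sigma'}$. Applying \eqref{e:cap} to $\sigma'$ and $g\sm Z$, we obtain
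\[
\Exp[X_Z\mid E\text{ is present}]\le\sum_{\Pi'\subseteq P}(\ell q)^{|\Pi'|}(2\lambda^2)^{|P\sm\Pi'|}\,2^{|P|}\theta'=C^{|P|}\theta'.
\]

For $t<\ell$, each monomial of $X_Z^t$ is a nonnegative multiple of the indicator that some such $E$ is present. Hence $\Exp[X_Z^{t+1}]\le C^{|P|}\theta'\,\Exp[X_Z^t]$. By Markov's inequality for $X_Z^\ell$, we have $X_Z\le2C^{|P|}\theta'$ except with probability $2^{-\ell}$. By the choice of $K$,
\[
2\rho^{-|P|}\cdot2C^{|P|}\theta'\le4q^{-|P|}2^{-H/10}\theta_\sigma .
\]
On the exceptional event we use $2\rho^{-|P|}X_Z\le2\rho^{-q}(1+\lambda^2)^q\le2^{p^2}$. Averaging over $Z$ proves the lemma.
\end{proof}

\subsection{Proof of Stability}

\begin{lemma}\label{l:stable}
The score \eqref{e:score} is $\theta$-stable.
\end{lemma}

\begin{proof}
Fix a label $y$. For a positive function $Q$ of the oracle and a set of labels $Z_0$, the \emph{ratio} of $Q$ and its \emph{sensitivity} are
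\[
r(Q,Z_0)=\frac{Q(f\sm Z_0)}{Q(f\sm(Z_0\cup\{y\}))},\qquad\quad \sens(Q,Z_0)=\Exp\nolimits_y|r(Q,Z_0)-1|.
\]
The sensitivity is a function of $f\sm y$. For a sum it is at most the largest sensitivity of a summand. For a minimum it is at most the sum of the sensitivities.

Call $\tau\in\sigma$ \emph{new} if it has the label $y$ at an open position, and \emph{old} otherwise. An old transcript is also old in all children. For $1\le d\le D$, let $\zeta_d(Z_0)$ be the largest sensitivity among the functions
\begin{equation}\label{e:list}
\theta_\sigma+F_\sigma(\cdot)\quad\text{and}\quad a_\sigma(\tau,\cdot),\qquad\text{where $\sigma$ has depth $d$ and $\tau\in\sigma$ is old.}
\end{equation}
We will show that $\zeta_d$ is essentially at most $\delta_d=(9q/\rho)^{D-d}\,2^{-H/11}$. To account for exceptional oracles, define
\[
\xi_d(Z_0)=(\zeta_d(Z_0)-\delta_d)^+,\qquad\quad e_d=\max_{Z_0}\Exp_f\xi_d(Z_0).
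\]

\medskip\noindent\textbf{Step 1: The functions in \eqref{e:list} always have ratio at least $\rho$.} Let $\tau$ be old. Conditioned on fitting, $Z$ contains $y$ with probability $\rho$, independently of its other elements. Restricting the expectation to this event gives $b_{\sigma,j,P}(\tau,g)\ge\rho\,b_{\sigma,j,P}(\tau,g\sm y)$. The same inequality follows for $a_\sigma$. In $F_\sigma$, old transcripts have $\mu^g_\sigma(\tau)=\mu_\sigma^{g\sm y}(\tau)$, and new ones have $\mu_\sigma^{g\sm y}(\tau)=0$. So it holds for $\theta_\sigma+F_\sigma$ too.

\medskip\noindent\textbf{Step 2: Depth $D$.} Here $a_\sigma=1$. In case (Q) there is no open position, so $F_\sigma$ is constant. In case (S), \eqref{e:state} gives $F_\sigma/\theta_\sigma\le2^{-3nD/4+s+DH}\le\delta_D$. In both cases $e_D=0$.

\medskip\noindent\textbf{Step 3: Old transcripts.} Let $\sigma$ have depth $0\le d<D$, and let $\tau\in\sigma$ be old. For a child $\sigma'$, let $\alpha$ and $\gamma$ be the ratios of $a_{\sigma'}(\tau,\cdot)$ and $\theta_{\sigma'}+F_{\sigma'}$. The ratio of $\hat a_{\sigma'}(\tau,\cdot)$ is $r_{\sigma'}=\alpha/\gamma$. Since $\alpha,\gamma\ge\rho$, both $\Exp_y|r_{\sigma'}-1|$ and $\Exp_y|1/r_{\sigma'}-1|$ are at most $2\zeta_{d+1}(Z_0)/\rho$.

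The ratio of $h=h_{\sigma,j,P}(\tau,\cdot)$ is $(\sum_{\sigma'}\omega_{\sigma'}/r_{\sigma'})^{-1}$, where $\omega$ is a probability vector determined by $f\sm y$. By convexity, it lies between $2-\sum\omega_{\sigma'}/r_{\sigma'}$ and $\sum\omega_{\sigma'}r_{\sigma'}$. Hence $\sens(h,Z_0)\le4\zeta_{d+1}(Z_0)/\rho$.

The ratio of $b=b_{\sigma,j,P}(\tau,\cdot)$ is an average of the ratios $r(h,Z_0\cup Z)$. In this average, $Z$ is conditioned on fitting and reweighted by $h(f\sm(Z_0\cup Z\cup\{y\}))$. By \eqref{e:state}, each normalization multiplies a weight by at least $2^{-s-DH-1}$, so $2^{-D(s+DH+1)}\le h\le1$. The reweighted law therefore has density at most $W=2^{p^4}$ with respect to the law of $Z$. Using $\zeta_{d+1}\le\delta_{d+1}+\xi_{d+1}$, we get
\begin{equation}\label{e:beta}
\sens(b,Z_0)\ \le\ \beta_d(Z_0):=\frac4\rho\Big(\delta_{d+1}+W\Exp_Z\xi_{d+1}(Z_0\cup Z)\Big).
\end{equation}
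It follows that $\sens(a_\sigma(\tau,\cdot),Z_0)\le q\beta_d(Z_0)$.

\medskip\noindent\textbf{Step 4: New transcripts.} Let $\tau\in\sigma$ have $y_j=y$ with $j$ open. We bound $a_\sigma$ by $\sum_Pb_{\sigma,j,P}$, which is determined by $f\sm y$ by Fact~\ref{f:indep}. The only factor of $\mu_\sigma$ that is not determined is the indicator at $j$, and its mean is at most $\lambda w_y$. So the expected contribution of new transcripts to $F_\sigma(f\sm Z_0)$, given $f\sm y$, is at most $\lambda\sum_{j,P}X_{\sigma,j,P}$. These variables are themselves determined by $f\sm y$. Define
\[
\chi(Z_0)=\lambda\,2^{s+DH}\sum_{\sigma,j,P}\big(X_{\sigma,j,P}-4q^{-|P|}2^{-H/10}\theta_\sigma\big)^+,
\]
where the sum is over all states of depth less than $D$. It has at most $2^{p^3}$ terms, so Lemma~\ref{l:conc} gives $\Exp_f\chi(Z_0)\le2^{p^4-\ell}$. As $12q\lambda2^{-H/10}\le2^{-H/11}$, every such state satisfies
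\begin{equation}\label{e:new}
\lambda\sum_{j,P}X_{\sigma,j,P}\le\big(2^{-H/11}+\chi(Z_0)\big)\,\theta_\sigma .
\end{equation}

\medskip\noindent\textbf{Step 5: Solving the recursion.} Steps 3 and 4 give $\zeta_d\le q\beta_d+2^{-H/11}+\chi$ for $1\le d<D$. Since $(4q/\rho)\delta_{d+1}+2^{-H/11}\le\delta_d$,
\[
e_d\le(4qW/\rho)\,e_{d+1}+2^{p^4-\ell}.
\]
With $e_D=0$, $D\le p$, and $\ell=p^6$, this yields $We_1\le2^{-p^5}$. Also, $\delta_1=2^{-H/11+o(H)}$ by \eqref{e:par}.

\medskip\noindent\textbf{Step 6: The score.} Take $Z_0=\emptyset$. There are three kinds of terms $(\tau,P_0)$ in \eqref{e:score}.
\begin{itemize}
\item If $y$ is not a label of $\tau$, only $c_{P_0}$ can change. By \eqref{e:beta}, its sensitivity is at most $q\beta_0(\emptyset)$.
\item If $y=y_i$ with $i\in P_0$, then $c_{P_0}$ does not change, by Fact~\ref{f:indep}. The factor at $i$ equals $\lambda^2w_y$ for $f\sm y$, and its expected increase is at most $\lambda w_y$. The expected relative change is at most $1/\lambda$.
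\item If $y=y_j$ with $j\notin P_0$, the term vanishes for $f\sm y$. Bound $c_{P_0}$ by $\sum_{P\supseteq P_0}b_{\sigma_z,j,P}$ and argue as in Step 4. For each $P_0$, these terms have total expectation at most $\lambda\sum_{j,P}X_{\sigma_z,j,P}$, to which \eqref{e:new} applies.
\end{itemize}
Hence, for all $z$ simultaneously,
\[
\Exp\nolimits_y|\Phi(z,f)-\Phi(z,f\sm y)|\le(1/\lambda+\eta)\big(\theta+\Phi(z,f\sm y)\big),
\]
where $\eta=q\beta_0(\emptyset)+(q+1)^R\big(2^{-H/11}+\chi(\emptyset)\big)$. By Step 5 and \eqref{e:par}, $\Exp_f\eta\le2^{-H/12}\le\lambda^{-2}$. So $\eta\le1/\lambda$ with probability at least $1-1/\lambda$, which proves \eqref{e:stable}.
\end{proof}

\section{Putting It All Together}

\begin{proof}[Proof of Theorem~\ref{t:general}]
We contradict Lemma~\ref{l:crit} using the score \eqref{e:score}, which is stable by Lemma~\ref{l:stable}. There are two cases, according to whether $G$ loses entropy noticeably often. Recall that $\varphi=\min(1,\Phi/\theta)$.

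\medskip\noindent\textbf{Case 1: $\Prob[N\ge2^{H/10-s}]<p^{-2}$.} By Lemma~\ref{l:good}, with probability $1-o(1)$ the run is good, $U(\emptyset)=\emptyset$, and $N<2^{H/10-s}$. Fix a balanced $w$ for which this remains true. Take $R_0=0$ and $\theta=2^{-s-1}$.

By Lemma~\ref{l:honest}, such a run by itself contributes at least $\theta$ to the score of its output. So $\Exp\varphi(G^f(u),f)\ge1-o(1)$. On the other hand, since $R_0=0$, the score vanishes outside the range of $G^f$. So $\varphi$ has mean at most $1/2$ on a uniform string. This contradicts Lemma~\ref{l:crit}.

\medskip\noindent\textbf{Case 2: $\Prob[N\ge2^{H/10-s}]\ge p^{-2}$.} By Lemma~\ref{l:good} and averaging, there are a balanced $w$ and a power of two $\nu\in[2^{H/10-s-1},1]$ such that, given $w$, the event
\[
\mathcal A=\{\text{the run is good and }\nu\le N<2\nu\}
\]
has probability at least $p^{-4}$. Take $R_0=R$ and $\theta=\nu/\lambda$.

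Let $N'(z,f)$ be the fraction of seeds whose run on $f$ lies in $\mathcal A$ and outputs $z$. By Lemma~\ref{l:honest}, $\Phi(z,f)\ge N'(z,f)/2$. For each $f$, summing over outputs shows that the runs in $\mathcal A$ with $N'<2N/\lambda$ have total probability at most $2/\lambda$. All other runs in $\mathcal A$ have $\Phi\ge N/\lambda\ge\theta$. Therefore
\[
\Exp_{f,u}\varphi(G^f(u),f)\ge p^{-4}-2/\lambda .
\]
On the other hand, $\sum_z\Phi(z,f)\le(q+1)^R(1+\lambda^2)^R=2^{o(H)}$ for every $f$, so
\[
\Exp_{f,z}\varphi(z,f)\le\frac{2^{o(H)}}{2^{s+1}\theta}\le2^{-H/10+o(H)} .
\]
The difference exceeds $2\eps=2p^{-10}$, again contradicting Lemma~\ref{l:crit}.

Thus neither (S) nor (Q) holds for infinitely many $n$.
\end{proof}

\section{Concluding Remarks and Open Problems}

The optimal seed length and the optimal number of calls now both lie between $\widetilde\Omega(n^2)$ and $\widetilde O(n^3)$. Our argument pays a polynomial factor for each critical call out of a total budget of $2^H$, so it stops when about $n$ calls are critical. Can this be overcome to prove a cubic bound, or is there a construction better than that of \cite{VZ12}?

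Holenstein and Sinha extended their bound to reductions with non-uniform advice, and to constructions that call $f$ at several input lengths. We have not done so, and it would be good to have Theorem~\ref{t:main} in these settings.

Finally, Theorem~\ref{t:general} says nothing when $\Delta=\Omega(n)$. It shows that a black-box derivation of \CETH{} from one-way functions, in the model of Definition~\ref{d:bb}, must use nearly exponential hardness in an essential way.

\end{document}
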